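\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{quest}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\SYT}{\operatorname{SYT}}
\newcommand{\Ruin}{\operatorname{Ruin}}
\newcommand{\Pl}{\operatorname{Pl}}
\newcommand{\tr}{\operatorname{tr}}
\DeclareMathOperator*{\Res}{Res}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\vr}{\mathbf{r}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\si}{\sigma}

\begin{document}

\title[Tableaux of bounded width and ruin probabilities]
{Tableaux of bounded width, ruin probabilities, and the edge of the
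Jack--Plancherel measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bounded Littlewood identities count standard Young tableaux of bounded width
by determinants whose size grows with the bound. We show that, once the number
of odd columns is fixed, the problem is one-dimensional: the distribution of
the width is exactly the ruin probability of an explicit queue. With a
different arrival rate, the same queue gives the distribution of the longest
increasing subsequence of a random permutation. With an arbitrary arrival rate,
it gives the first row of the Jack--Plancherel measure. We extend this to an
exact difference equation for any number of rows. As the main application, we
prove that the longest rows of a Jack--Plancherel partition converge jointly to
the Airy$_\beta$ point process for every $\beta>0$. We also obtain the limit
under a critical deformation, and convergence of all moments of the first row.
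A further corollary gives recurrences of the shape conjectured by Bergeron,
Favreau and Krob.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

A {\it bounded Littlewood identity} evaluates a sum of Schur functions over
partitions with at most $k$ columns. Huh, Kim, Krattenthaler and
Okada~\cite{HKKO} recently evaluated the refined sums in which the number $r$
of columns of odd length is prescribed. Their identities count, in particular,
the set $\SYT_{n,k}[r]$ of standard Young tableaux of size~$n$ with at most $k$
columns, of which exactly $r$ are odd. (Definitions are collected in
Section~\ref{sec:pre}.) The answers are determinants of size about $k/2$, or
numbers of walks in a chamber of that dimension. Gessel's formula~\cite{Ge} for
permutations without long increasing subsequences is of the same nature.

Such formulas give the distribution of the width of a random tableau. They are
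the starting point of the limit theorems of Baik, Deift and
Johansson~\cite{BDJ} and of Baik and Rains~\cite{BR2}. However, the determinants
are hard to analyse when $k$ grows with~$n$, and they are not available for the
Jack deformation of the problem. In this article we
(1)~replace the determinants by a single random walk on an interval,
(2)~extend this description to every Jack parameter and to several rows, and
(3)~use it to find the limit law of the longest rows.

\begin{defn}\label{def:queue}
Let $\theta>0$ and $K>0$. The {\it $(\theta,K)$-queue} is the Markov chain on
pairs $(j,r)$ of nonnegative integers with the transitions
\begin{align*}
(j,r)&\to(j-1,r+1)&&\text{at rate }\theta j&&\text{(an {\it arrival}\/)},\\
(j,r)&\to(j,r-1)&&\text{at rate }r(K-r)&&\text{(a {\it service}\/)}.
\end{align*}
It stops as soon as $j=0$ or $r\ge K$. We write $\Ruin_\theta(j,r;K)$ for the
probability that the queue started at $(j,r)$ stops in a state whose second
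coordinate is at least~$K$.
\end{defn}

We now describe the results section by section.

\medskip
{\sc Overview --- Section~\ref{sec:SYT}: tableaux with a fixed number of odd
columns.}
By the Robinson--Schensted correspondence, there are $n!/(2^jj!\,r!)$ standard
Young tableaux of size $n=2j+r$ with $r$ odd columns. The queue tells us how
their widths are distributed.

\begin{thm}[\sc Tableaux of bounded width]\label{thm:SYT}
For integers $j,r\ge0$ and $k\ge1$, and $n=2j+r$, we have
\[
|\SYT_{n,k}[r]|=\frac{n!}{2^jj!\,r!}\,\bigl(1-\Ruin_2(j,r;k+1)\bigr).
\]
\end{thm}

The proof is an integration by parts on the orthogonal group. Closing a linear
system by inserting elementary symmetric functions into an integral is an idea
of Aomoto~\cite{Ao}, and systems of this kind are well known for Selberg-type
integrals; see~\cite{FR}. What matters here is that the system describes a
Markov chain.

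\medskip
{\sc Overview --- Section~\ref{sec:strip}: arbitrary Jack parameter and several
rows.}
Let $\Pl_n$ be the Jack--Plancherel measure with parameter $\theta$ on
partitions of~$n$; see~\eqref{eq:Pl}.

\begin{thm}[\sc The first row]\label{thm:Jack}
For $\theta>0$, integers $n\ge0$ and $K\ge1$, and $\ka$ distributed according to
$\Pl_n$, we have
\[
\PP(\ka_1\ge K)=\Ruin_\theta(n,0;K).
\]
In particular, a uniformly random permutation of size $n$ has an increasing
subsequence of length~$K$ with probability $\Ruin_1(n,0;K)$.
\end{thm}

For example, $\Ruin_1(4,0;3)=\frac35\cdot\frac7{12}+\frac25\cdot\frac16
=\frac{10}{24}$, and $10$ permutations of size $4$ contain the pattern $123$.

Theorem~\ref{thm:Jack} is the simplest case of our central identity. In
Definition~\ref{def:strip} we grow a random horizontal strip on $\ka$, one cell
at a time. This produces partitions $\ka=\nu^0\subset\nu^1\subset\cdots$. Fix
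cells $\square_a=(i_a,m_a)$ for $1\le a\le p$, and put
$K_a=m_a-\theta(i_a-1)$. For $\vr=(r_1,\dots,r_p)$ let
\begin{equation}\label{eq:T}
T(j;\vr)=\PP_j\bigl(\square_a\in\nu^{r_a}\text{ for all }a\bigr),
\end{equation}
where $\PP_j$ indicates that $\ka$ has distribution $\Pl_j$. Let $\one_{[s,t]}$
be the indicator vector of $\{s,\dots,t\}$.

\begin{thm}[\sc The difference equation]\label{thm:main}
Let $j\ge1$ and $0=r_0\le r_1\le\dots\le r_p$. Put $H_a=K_a-r_a$ and
$H_{p+1}=0$. Then
\begin{multline}\label{eq:main}
\theta j\,\bigl(T(j-1;\vr+\one_{[1,p]})-T(j;\vr)\bigr)\\
+\sum_{1\le s\le t\le p}(r_s-r_{s-1})(H_t-H_{t+1})
\bigl(T(j;\vr-\one_{[s,t]})-T(j;\vr)\bigr)=0,
\end{multline}
where the terms with $r_s=r_{s-1}$ are omitted.
\end{thm}

This equation describes $p$ coupled queues; see Remark~\ref{rem:rect}.

\medskip
{\sc Overview --- Section~\ref{sec:rec}: recurrences.}
Let $t_k(n)$ be the number of standard Young tableaux of size $n$ and width at
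most~$k$. Let $u_k(n)$ be the number of permutations of size $n$ with no
increasing subsequence of length $k+1$. We set both equal to $0$ for $n<0$.
Gessel~\cite{Ge} showed that these sequences are P-recursive. Bergeron, Favreau
and Krob~\cite{BFK} conjectured recurrences of the following shape; see
also~\cite{BG}.

\begin{thm}\label{thm:rec}
Let $k\ge1$ and $\ell=\lfloor k/2\rfloor$. There are polynomials $A_i$ of degree
at most $\ell$ and $B_i$ of degree at most $k-1$ such that, for $n\ge1$,
\begin{align}
\prod_{r=1}^{\ell}\bigl(n+r(k-r)\bigr)\,t_k(n)
&=\sum_{i=1}^{\ell+1}A_i(n)\,t_k(n-i),\label{eq:rec1}\\
\prod_{r=1}^{k-1}\bigl(n+r(k-r)\bigr)\,u_k(n)
&=\sum_{i=1}^{\lfloor(k+1)/2\rfloor}B_i(n)\,u_k(n-i).\label{eq:rec2}
\end{align}
\end{thm}

\medskip
{\sc Overview --- Sections~\ref{sec:one} and~\ref{sec:joint}: the edge limit.}
For $\beta>0$ and $w\in(-\infty,\infty]$, let
$-\xi^w_1<-\xi^w_2<\cdots$ be the eigenvalues of the {\it stochastic Airy
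operator}
\begin{equation}\label{eq:SAO}
-\frac{d^2}{dt^2}+t+\frac2{\sqrt\beta}B'(t)
\end{equation}
on $[0,\infty)$, where $B$ is a Brownian motion. The boundary condition is
$f'(0)=wf(0)$, to be read as $f(0)=0$ if $w=\infty$; see~\cite{RRV,BV}. The
points $\xi_i^\infty$ form the Airy$_\beta$ point process, and $\xi_1^\infty$
has the Tracy--Widom law with parameter~$\beta$.

\begin{thm}[\sc The edge limit]\label{thm:edge}
Let $\theta>0$ and $\beta=2\theta$. Let $r=r(n)$ be nonnegative integers with
\[
\frac{\sqrt{\theta n}-r}{\theta^{2/3}n^{1/3}}\longrightarrow
w\in(-\infty,\infty].
\]
Then, under $\PP_n$ and for every $p\ge1$,
\[
\left(\frac{\nu^{r}_i-2\sqrt{\theta n}}{\theta^{5/6}n^{1/6}}\right)_{1\le i\le p}
\longrightarrow(\xi^w_1,\dots,\xi^w_p)
\]
in distribution. In particular ($r=0$), the longest rows of a Jack--Plancherel
partition converge to the Airy$_\beta$ point process. In this case all moments
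of the rescaled first row converge as well.
\end{thm}

Several cases of this theorem are known. For $\theta=1$ and $r=0$ it is due to
Baik, Deift and Johansson~\cite{BDJ} if $p=1$, and to \cite{BOO,Jo,Ok} for
general~$p$. Baik and Rains~\cite{BR2,BR3} treated the first row for
$\theta=\frac12$ and $\theta=2$, and found the deformed laws of the first row
for $\theta=1,2$. The Airy$_\beta$ limit for general $\theta$ was posed as an
open problem by Do\l\c{e}ga and F\'eray~\cite{DF}. Guionnet and
Huang~\cite{GH} proved it for $\beta\ge1$, by means of rigidity estimates and a
comparison with continuous ensembles. To our knowledge, the range $\beta<1$ is
new, as are the deformed limit and the convergence of moments for
general~$\beta$.

For continuous $\beta$-ensembles, the corresponding theorems of Ram\'\i rez,
Rider and Vir\'ag~\cite{RRV} and of Bloemendal and Vir\'ag~\cite{BV} rest on the
tridiagonal matrices of Dumitriu and Edelman~\cite{DE}. In our proof,
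Theorem~\ref{thm:main} takes the place of a matrix model: the queues are exact
discrete versions of the Riccati diffusions of~\cite{RRV}. We rely on
\cite{RRV,BV} for the properties of the limit.

\medskip
{\sc Overview --- Section~\ref{sec:questions}: final questions.}
We end with three problems that we have not solved.

\section{Definitions}\label{sec:pre}

We identify a partition $\la$ with its set of cells $(i,m)$, $1\le m\le\la_i$.
Its size is $|\la|$, its number of parts is $\ell(\la)$, and its {\it width} is
$\la_1$. We write $f^\la$ for the number of standard Young tableaux of
shape~$\la$. Schur functions and elementary symmetric functions are denoted by
$s_\la$ and $e_r$, as in~\cite{Mac}.

Fix $\theta>0$. The {\it content} of the cell $(i,m)$ is $m-1-\theta(i-1)$. Thus
the cell $\square_a$ in~\eqref{eq:T} has content $K_a-1$. The {\it
Jack--Plancherel measure} on partitions of $n$ is
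\begin{equation}\label{eq:Pl}
\Pl_n(\la)=\frac{n!\,\theta^n}
{\prod_{s\in\la}(a(s)+\theta l(s)+\theta)(a(s)+\theta l(s)+1)},
\end{equation}
where $a(s)$ and $l(s)$ are the arm and leg lengths. For $\theta=1$ it equals
$(f^\la)^2/n!$. By Schensted's theorem, $\la_1$ is then distributed as the
length of the longest increasing subsequence of a random permutation.

Let $\nu/\ka$ be a horizontal strip, that is,
$\nu_1\ge\ka_1\ge\nu_2\ge\ka_2\ge\cdots$. Choose $N>\ell(\ka)$ and put
\begin{equation}\label{eq:G}
G_{\ka,\nu}(y)=\frac{\prod_{i=1}^{N-1}(y-z_i)}{\prod_{i=1}^{N}(y-x_i)},
\qquad x_i=\nu_i-\theta(i-1),\quad z_i=\ka_i-\theta i.
\end{equation}
This function does not depend on~$N$. The number $x_i$ is the content of the
cell $(i,\nu_i+1)$, and we have $x_1>z_1\ge x_2>z_2\ge\cdots$. Hence the
residues of $G_{\ka,\nu}$ at the $x_i$ are nonnegative and add up to~$1$. The
residue at $x_i$ vanishes exactly when $i\ge2$ and $\nu_i=\ka_{i-1}$.

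\begin{defn}\label{def:strip}
The {\it strip process} on $\ka$ starts with $\nu^0=\ka$. Given $\nu^{b-1}$, we
obtain $\nu^b$ by adding a cell to row $i$ with probability
$\Res_{y=x_i}G_{\ka,\nu^{b-1}}(y)$. We write $y_b$ for the content of the added
cell.
\end{defn}

Every $\nu^b/\ka$ is a horizontal strip. (For related dynamics on interlacing
partitions, see~\cite{BP}.) The first step of the process is Kerov's transition
measure. The only fact about $\Pl_n$ that we need is his description of the
transition and cotransition measures.

\begin{thm}[\sc Kerov \cite{Ke}]\label{thm:Kerov}
Let $|\ka|=j\ge1$, and let $\ka^-$ be a partition obtained from $\ka$ by
removing a cell of content $c$ from row~$i$. Then
\[
\theta j\,\Pl_{j-1}(\ka^-)\Res_{y=c}G_{\ka^-,\ka^-}(y)
=-\Pl_j(\ka)\Res_{y=z_i}\frac1{G_{\ka,\ka}(y)}.
\]
\end{thm}

\section{Tableaux with a fixed number of odd columns: proof of
Theorem~\ref{thm:SYT}}\label{sec:SYT}

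Fix $k$ and write $a(n,r)=|\SYT_{n,k}[r]|$. We start from an integral formula of
the kind requested in the last section of~\cite{HKKO}. It is essentially
contained in the work of Baik and Rains~\cite{BR1}.

\begin{lem}\label{lem:Haar}
With respect to the Haar probability measure on $O(k)$, we have
\[
a(n,r)=\int(\tr O)^n\,e_r(O)\,dO.
\]
\end{lem}

\begin{proof}
We have $(\tr O)^n=\sum_{|\mu|=n}f^\mu s_\mu(O)$. The product $s_\mu e_r$ is the
sum of all $s_\la$ for which $\la/\mu$ is a vertical strip of size~$r$. The
integral of $s_\la$ is $1$ if $\la$ has at most $k$ parts, all even, and it is
$0$ otherwise \cite[Chapter~VII, Section~3]{Mac}. For given $\mu$, such a $\la$
exists if and only if $\ell(\mu)\le k$ and $\mu$ has $r$ odd rows, and it is
then unique. Conjugating $\mu$ gives the claim.
\end{proof}

\begin{prop}\label{prop:three}
For $n\ge1$ and $0\le r\le k$, we have
\begin{equation}\label{eq:three}
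\bigl(n+r(k-r)\bigr)a(n,r)=n(r+1)\,a(n-1,r+1)+n(k-r+1)\,a(n-1,r-1).
\end{equation}
\end{prop}

\begin{proof}
For $a<b$ let $X_{ab}=E_{ab}-E_{ba}$, and let $\partial_{ab}f(O)$ be the
derivative of $f(Oe^{sX_{ab}})$ at $s=0$. On the basis vector of
$\bigwedge^r\RR^k$ indexed by a set $S$, the square of the action of $X_{ab}$ is
$-1$ if exactly one of $a,b$ lies in $S$, and $0$ otherwise. Hence
$\sum_{a<b}\partial_{ab}^2e_r=-r(k-r)e_r$. Integration by parts gives
\begin{equation}\label{eq:ibp}
r(k-r)\,a(n,r)=n\int(\tr O)^{n-1}\sum_{a<b}(\partial_{ab}\tr O)
(\partial_{ab}e_r)\,dO.
\end{equation}

Let $D=\det(1+uO)=\sum_re_ru^r$ and $A=uO(1+uO)^{-1}$. Then
$\partial_{ab}D=D\tr(AX_{ab})$ and $D\tr A=u\,\partial_uD$. Since
$AO^t=u(1-A)$ and $AO=O-A/u$, we have
\[
\sum_{a<b}\tr(OX_{ab})\tr(AX_{ab})=\tr(AO^t)-\tr(AO)
=u(k-\tr A)+u^{-1}\tr A-\tr O.
\]
We multiply by $D$ and take the coefficient of $u^r$. This shows that the sum
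in~\eqref{eq:ibp} equals $(k-r+1)e_{r-1}+(r+1)e_{r+1}-(\tr O)e_r$, which
yields~\eqref{eq:three}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:SYT}]
Put $F(j,r)=2^jj!\,r!\,a(2j+r,r)/(2j+r)!$ and $K=k+1$. Then \eqref{eq:three}
becomes
\[
\bigl(2j+r(K-r)\bigr)F(j,r)=2j\,F(j-1,r+1)+r(K-r)\,F(j,r-1).
\]
Moreover, $F(j,r)=0$ for $r\ge K$, and $F(0,r)=1$ for $r<K$. The function
$1-\Ruin_2(j,r;K)$ satisfies the same conditions, and they determine it by
induction on $2j+r$.
\end{proof}

\section{The difference equation: proofs of Theorems~\ref{thm:Jack}
and~\ref{thm:main}}\label{sec:strip}

Put $\delta_b=y_b-(b-1)$. We first express an arrival in terms of the variables
$\delta_b$ (Lemma~\ref{lem:arrival}). We then show that these variables can be
exchanged (Lemma~\ref{lem:exchange}), which converts them into services.

\begin{lem}\label{lem:moments}
We have $\EE[\delta_b\mid\nu^0,\dots,\nu^{b-1}]=0$. Moreover, the numbers
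$v_i=-\Res_{y=z_i}1/G_{\ka,\nu^r}(y)$ satisfy
\begin{equation}\label{eq:var}
\sum_iv_i=\theta|\ka|+\delta_1+\dots+\delta_r.
\end{equation}
\end{lem}

\begin{proof}
Let $P_d=\sum_ix_i^d-\sum_iz_i^d$. Expanding \eqref{eq:G} at infinity gives
\[
G_{\ka,\nu}(y)=\frac1y+\frac{P_1}{y^2}+\cdots,\qquad
\frac1{G_{\ka,\nu}(y)}=y-P_1-\frac{P_2-P_1^2}{2y}+\cdots.
\]
Since $P_1=|\nu|-|\ka|$, the first expansion shows that $y_b$ has conditional
mean $b-1$. The second shows that $\sum_iv_i=(P_2-P_1^2)/2$. For $\nu=\ka$ we
have
\[
P_2=\theta^2(N-1)^2+\sum_{i=1}^{N-1}\bigl(2\theta\ka_i-\theta^2(2i-1)\bigr)
=2\theta|\ka|.
\]
The $b$-th step increases $P_2$ by $2y_b+1$ and $P_1^2$ by $2b-1$. This
proves~\eqref{eq:var}.
\end{proof}

\begin{lem}\label{lem:arrival}
For $j\ge1$ and any function $\Phi$ of $r+1$ partitions, we have
\[
\theta j\,\EE_{j-1}\bigl[\Phi(\nu^1,\dots,\nu^{r+1})\bigr]
=\EE_j\bigl[\Phi(\nu^0,\dots,\nu^r)\,(\theta j+\delta_1+\dots+\delta_r)\bigr].
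\]
\end{lem}

\begin{proof}
Deleting the first partition from a path of the strip process leaves another
such path. Fix a path $\pi=(\ka=\nu^0,\dots,\nu^r)$ with $|\ka|=j$. Let $\ka^-$
be a partition obtained by removing a cell from row $i$ of $\ka$, and let
$z=\ka_i-\theta i$. We claim that
\begin{equation}\label{eq:path}
\theta j\,\PP_{j-1}(\ka^-,\nu^0,\dots,\nu^r)=\PP_j(\pi)\,v_i.
\end{equation}

A cell of $\nu^r/\ka$ in one of the first $i$ rows has content greater than $z$.
A cell in a lower row has content at most $z-1$, with equality only for
$(i+1,\ka_i)$. In particular, $y_b\ne z$ for all~$b$. From
\begin{equation}\label{eq:shift}
G_{\ka,\nu^b}(y)=G_{\ka,\nu^{b-1}}(y)\,\frac{y-y_b}{y-y_b-1}
\end{equation}
we therefore obtain
\begin{equation}\label{eq:vi}
v_i=-\Res_{y=z}\frac1{G_{\ka,\ka}(y)}\cdot\prod_{b=1}^r\frac{y_b+1-z}{y_b-z}.
\end{equation}
If $\nu^r/\ka^-$ is not a horizontal strip, then $(i+1,\ka_i)\in\nu^r$, and both
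sides of~\eqref{eq:path} vanish. Otherwise we use
\[
G_{\ka^-,\nu}(y)=G_{\ka,\nu}(y)\,\frac{y+1-z}{y-z}.
\]
Thus the probability of the step $\nu^{b-1}\to\nu^b$ in the process on $\ka^-$
is its probability in the process on $\ka$, multiplied by the $b$-th factor of
the product in~\eqref{eq:vi}. Theorem~\ref{thm:Kerov} accounts for the initial
step $\ka^-\to\ka$, and \eqref{eq:path} follows.

If row $i$ has no removable cell, then $x_{i+1}=z_i$ and $v_i=0$. To finish, we
multiply \eqref{eq:path} by $\Phi(\pi)$, sum over $i$ and $\pi$, and
apply~\eqref{eq:var}.
\end{proof}

\begin{lem}\label{lem:exchange}
Let $1\le b\le b'\le r$, and let $\Phi$ be a function of
$(\nu^0,\dots,\nu^r)$ that does not depend on $\nu^b,\dots,\nu^{b'-1}$. Then
$\EE_j[\Phi\,\delta_b]=\EE_j[\Phi\,\delta_{b'}]$.
\end{lem}

\begin{proof}
It suffices to treat $b'=b+1$. Fix all partitions of the path except $\nu^b$. If
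the two cells of $\nu^{b+1}/\nu^{b-1}$ lie in the same row, then
$\delta_{b+1}=\delta_b$. Otherwise they can be added in either order, and their
contents $c,c'$ satisfy $|c-c'|>1$. Write $G=G_{\ka,\nu^{b-1}}$.
By~\eqref{eq:shift}, the two steps with $(y_b,y_{b+1})=(c,c')$ have probability
\[
\Res_{y=c}G(y)\,\Res_{y=c'}G(y)\,\frac{c'-c}{c'-c-1}.
\]
After multiplication by $\delta_{b+1}-\delta_b=c'-c-1$, this is antisymmetric in
$c$ and~$c'$. The probabilities of the other steps do not depend on $\nu^b$, so
the two orders cancel.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\Phi$ be the indicator of the event in~\eqref{eq:T}. By
Lemma~\ref{lem:arrival}, the first line of~\eqref{eq:main} equals
$\sum_{b=1}^{r_p}\EE_j[\Phi\delta_b]$. By Lemma~\ref{lem:exchange}, this is
\begin{equation}\label{eq:blocks}
\sum_{s:\,r_s>r_{s-1}}(r_s-r_{s-1})\,\EE_j[\Phi\,\delta_{r_s}].
\end{equation}

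Fix $s$ with $r_s>r_{s-1}$. For $s\le t\le p$, let $\Phi_t$ be the indicator
obtained by replacing $\vr$ by $\vr-\one_{[s,t]}$, and let $\Phi_{s-1}=\Phi$.
The difference $\Phi_{t-1}-\Phi_t$ vanishes unless $\square_t$ is the cell added
at step~$r_t$. In that case $\delta_{r_t}=(K_t-1)-(r_t-1)=H_t$. Hence
\[
\EE_j[\Phi_{t-1}\delta_{r_t}]
=H_t\,\EE_j[\Phi_{t-1}-\Phi_t]+\EE_j[\Phi_t\,\delta_{r_t}].
\]
If $t<p$, then $\Phi_t$ does not depend on $\nu^b$ for $r_t\le b<r_{t+1}$. So
the last term equals $\EE_j[\Phi_t\delta_{r_{t+1}}]$ by
Lemma~\ref{lem:exchange}. If $t=p$, the last term vanishes by
Lemma~\ref{lem:moments}. Therefore
\[
\EE_j[\Phi\,\delta_{r_s}]=\sum_{t=s}^pH_t\,\EE_j[\Phi_{t-1}-\Phi_t]
=\sum_{t=s}^p(H_t-H_{t+1})\,\EE_j[\Phi-\Phi_t].
\]
Substituting this in \eqref{eq:blocks} gives~\eqref{eq:main}.
\end{proof}

For a single cell $(i,m)$ and $K=m-\theta(i-1)$, the theorem says that
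\begin{equation}\label{eq:single}
\theta j\,\bigl(T(j-1;r+1)-T(j;r)\bigr)=r(K-r)\bigl(T(j;r)-T(j;r-1)\bigr)
\end{equation}
for all $j\ge1$ and $r\ge0$.

\begin{proof}[Proof of Theorem~\ref{thm:Jack}]
Take the cell $(1,K)$. A horizontal strip of size $r$ meets $r$ columns, so
$T(j;r)=1$ for $r\ge K$. If $j=0$, then $\nu^r=(r)$, so $T(0;r)=0$ for $r<K$.
By \eqref{eq:single} and induction on $2j+r$, we get
$T(j;r)=\Ruin_\theta(j,r;K)$. Now set $r=0$.
\end{proof}

Comparing with Theorem~\ref{thm:SYT}, we see that for $\theta=2$ the number
$\nu^r_1$ is distributed as the width of a random standard Young tableau of size
$2j+r$ with $r$ odd columns.

\begin{rem}\label{rem:rect}
Suppose that all $H_a$ are nonnegative. We couple the $(\theta,K_a)$-queues as
follows. They share their arrivals. Points fall on the plane at unit rate per
unit area, and a point serves queue $a$ if it lies in the rectangle
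$[0,r_a]\times[0,H_a]$. Call a state {\it admissible} if
$(r_a-r_b)(H_a-H_b)\le0$ for all $a,b$. At such a state we can number the queues
so that $r_a$ weakly increases and $H_a$ weakly decreases. The set of queues
served by a point is then an interval, and the interval $[s,t]$ is served at
rate $(r_s-r_{s-1})(H_t-H_{t+1})$. So Theorem~\ref{thm:main} says that $T$ is
harmonic for the coupled queues at every admissible state.
\end{rem}

\section{Recurrences: proof of Theorem~\ref{thm:rec}}\label{sec:rec}

Both recurrences arise by eliminating the index~$r$.

\begin{proof}[Proof of \eqref{eq:rec1}]
Let $q(r)=r(k-r)$ and $m_s(n)=\sum_rq(r)^sa(n,r)/n!$, with $m_s(n)=0$ for $n<0$.
By \eqref{eq:three}, for $n\ge1$,
\[
n\,m_s(n)+m_{s+1}(n)=\sum_{r=0}^k\frac{a(n-1,r)}{(n-1)!}
\bigl(r\,q(r-1)^s+(k-r)\,q(r+1)^s\bigr).
\]
The last factor is a polynomial in $r$ of degree at most $2s+1$ that is
invariant under $r\mapsto k-r$. It is therefore a polynomial in $q(r)$ of degree
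at most~$s$. Thus $n\,m_s(n)+m_{s+1}(n)$ is a linear combination of
$m_0(n-1),\dots,m_s(n-1)$ with constant coefficients. This relation holds
trivially for $n\le0$. By induction,
\[
m_s(n)=(-n)^sm_0(n)+\sum_{i=1}^sb_{s,i}(n)\,m_0(n-i),\qquad\deg b_{s,i}\le s-i.
\]
The product $\prod_{r'=0}^\ell(q(r)-q(r'))$ vanishes for $0\le r\le k$. This
gives a linear relation between $m_0,\dots,m_{\ell+1}$, which takes the form
\[
\prod_{r=0}^\ell\bigl(n+q(r)\bigr)\,m_0(n)=\sum_{i=1}^{\ell+1}b_i(n)\,m_0(n-i),
\qquad\deg b_i\le\ell+1-i.
\]
Since $m_0(n)=t_k(n)/n!$, multiplication by $(n-1)!$ gives~\eqref{eq:rec1}.
\end{proof}

\begin{proof}[Proof of \eqref{eq:rec2}]
Let $y(n,r)=(1-\Ruin_1(n-r,r;k+1))/((n-r)!\,r!)$ for $0\le r\le n$, and
$y(n,r)=0$ otherwise. For $0\le r\le k$, the first step of the queue gives
\[
(r+1)\,y(n,r+1)=\bigl(n+q(r)\bigr)y(n,r)-(k+1-r)\,y(n-1,r-1).
\]
By induction, for $0\le r\le k+1$,
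\[
r!\,y(n,r)=\prod_{s=0}^{r-1}\bigl(n+q(s)\bigr)\,y(n,0)
+\sum_{1\le i\le r/2}c_{r,i}(n)\,y(n-i,0),
\]
with $\deg c_{r,i}\le r-2i$. We have $y(n,k+1)=0$, and $y(n,0)=u_k(n)/n!^2$ by
Theorem~\ref{thm:Jack}. It remains to take $r=k+1$ and multiply by $(n-1)!^2$.
\end{proof}

\section{The edge limit of a single row}\label{sec:one}

From now on $\beta=2\theta$ is fixed. In this section we pass to the limit
in~\eqref{eq:single}. Most of the work goes into the boundary conditions.

\subsection{The limiting objects}
Consider the diffusion
\begin{equation}\label{eq:SDE}
dW=(x+t-W^2)\,dt+\sqrt{2/\theta}\,dB,\qquad W(t_0)=w\in(-\infty,\infty].
\end{equation}
It is restarted at $+\infty$ whenever it explodes to $-\infty$. Let $N(t_0,w,x)$
be the number of explosions, the same $B$ being used for all parameters. Put
$F_i(x,w)=\PP(\xi^w_i\le x)$ and $F_0=0$. The following facts are from
\cite{RRV} and \cite[Theorem~1.7 and Section~4]{BV}.

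\begin{thm}[\sc Ram\'\i rez--Rider--Vir\'ag, Bloemendal--Vir\'ag]\label{thm:BV}
\leavevmode
\begin{enumerate}
\item[(1)] For fixed $x$ and $w$, almost surely $N(0,w,x)$ is finite and equals
the number of $i$ with $\xi_i^w\ge x$. In particular,
$\PP(N(t_0,w,x)\ge i)=1-F_i(x+t_0,w)$.
\item[(2)] On $\RR^2$, the function $F_i$ is the unique bounded solution of
\begin{equation}\label{eq:PDE}
\partial_tF+\theta^{-1}\partial_w^2F+(t-w^2)\,\partial_wF=0
\end{equation}
such that $F\to1$ as $t,w\to\infty$ together, and
$F(t,w)\to F_{i-1}(t_0,\infty)$ as $w\to-\infty$ and $t\to t_0\in\RR$. For $i=1$
the last condition reads: $F\to0$ as $w\to-\infty$ with $t$ bounded above.
Moreover, $F_i(t,\infty)=\lim_{w\to\infty}F_i(t,w)$.
\end{enumerate}
\end{thm}

The boundary condition for $F_{i+1}$ implies that $F_i(t,\infty)$ is continuous.
Since solutions of \eqref{eq:SDE} with the same $x$ do not cross, we also have
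\begin{equation}\label{eq:Sturm}
N(t_0,w',x)\le N(t_0,w,x)\le N(t_0,\infty,x)+1\qquad\text{for }w\le w'.
\end{equation}

Given a large parameter $\si$, we put $h=(\theta\si^2)^{-1/3}$ and attach to
$(j,r,K)$ the coordinates
\begin{equation}\label{eq:coord}
t=(\si^2-\theta j)h^2,\qquad w=(\si-r)h,\qquad x=(K-2\si)\si h^2.
\end{equation}
The goal of this section is the following statement.

\begin{prop}\label{prop:one}
Fix $i\ge1$, and let $T(j;r)=\PP_j((i,m)\in\nu^r)$ and $K=m-\theta(i-1)$. Suppose
that $\si\to\infty$ and that the coordinates \eqref{eq:coord} converge to
$(t,w,x)\in\RR\times(-\infty,\infty]\times\RR$. Then
$T(j;r)\to1-F_i(x+t,w)$.
\end{prop}

Replacing $\si$ by $K/2$ changes the limit of the coordinates to $(x+t,w,0)$. For
the rest of this section we therefore take $\si=K/2>0$. Then
\begin{equation}\label{eq:rates}
\theta j=\si^2(1-\theta ht),\qquad r(K-r)=\si^2(1-\theta hw^2).
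\end{equation}
An arrival moves $(t,w)$ to $(t+\theta h^2,w-h)$, and a service moves it to
$(t,w+h)$. We observe the queue at its jumps. It stops after at most $2j+r$
steps, and $T$ is a martingale along it by~\eqref{eq:single}. The probability
$\gamma$ that the next step is an arrival satisfies
\begin{equation}\label{eq:gamma}
2\gamma-1=\frac{\theta h\,(w^2-t)}{2-\theta h\,(t+w^2)}.
\end{equation}

\subsection{Four lemmas}

\begin{lem}\label{lem:mono}
The function $T(j;r)$ is weakly increasing in $r$ and in~$j$.
\end{lem}

\begin{proof}
Monotonicity in $r$ is clear. By \eqref{eq:single}, it follows that
$T(j-1;r+1)\ge T(j;r)$ for $r<K$, and that
$T(j;r)\ge T(j-1;r+1)\ge T(j-1;r)$ for $r\ge K$.

For $r<K$ we prove $T(j;r)\ge T(j-1;r)$ by induction on $2j+r$. If $j=1$, the
right-hand side is~$0$. If $j\ge2$, let $\gamma\ge\gamma'$ be the arrival
probabilities at $(j,r)$ and $(j-1,r)$. By \eqref{eq:single} and the induction
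hypothesis,
\[
T(j;r)\ge\gamma\,T(j-2;r+1)+(1-\gamma)\,T(j-1;r-1),
\]
where the last term is absent if $r=0$. We have
$T(j-2;r+1)\ge T(j-1;r)\ge T(j-1;r-1)$. So replacing $\gamma$ by $\gamma'$ does
not increase the right-hand side, and it turns it into $T(j-1;r)$.
\end{proof}

The next lemma shows that, at ruin, the question about row $i$ turns into a
question about row $i-1$ with an empty queue.

\begin{lem}\label{lem:restart}
Let $i\ge2$, $R=\lceil K\rceil$ and $T^-(j)=\PP_j((i-1,m)\in\ka)$. Then
$T(j;r)\le T^-(j)$ for all $r$, and for $1\le J\le j$ we have
\[
T(j;R)\ge T^-(j-J)-\frac{\theta j\,(1+\log R)}{JR}.
\]
\end{lem}

\begin{proof}
The first claim follows from $\nu^r_i\le\ka_{i-1}$. Fix $\ka$. In \eqref{eq:G},
the numbers $x_2,\dots,x_N$ take only finitely many values, and
$x_1\le\ka_1+r$. So, as long as $\nu_i^r<\ka_{i-1}$, the residue at $x_i$ is at
least $c/(r+1)$ for some $c=c(\ka)>0$. Since the harmonic series diverges,
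almost surely $\nu^r_i=\ka_{i-1}$ for large~$r$. Hence $T(l;r)\to T^-(l)$ as
$r\to\infty$.

For $r>R$ and $1\le l\le j$, Equation \eqref{eq:single} and Lemma~\ref{lem:mono}
give
\[
r(r-K)\bigl(T(l;r)-T(l;r-1)\bigr)\le\theta j\,\bigl(T(l;r)-T(l-1;r)\bigr).
\]
We divide by $r(r-K)$ and sum over $j-J<l\le j$ and $r>R$. The right-hand side
telescopes in $l$, so that
\[
\sum_{l=j-J+1}^j\bigl(T^-(l)-T(l;R)\bigr)\le\theta j\sum_{s\ge1}\frac1{s(s+R)}
\le\frac{\theta j\,(1+\log R)}R.
\]
By Lemma~\ref{lem:mono}, every term on the left is at least $T^-(j-J)-T(j;R)$.
\end{proof}

Next we show that the queue crosses the regions of large $|w|$ quickly.

\begin{lem}\label{lem:fast}
Let $L>0$, let $M$ be large in terms of $L$ and $\theta$, and let $\si$ be large
in terms of $M$, $L$ and $\theta$. Start the queue at $(t_0,w_0)$ with
$|t_0|\le L$.
\begin{enumerate}
\item[(1)] If $w_0\ge M$ and $0<\eta\le1$, then with probability at least
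$1-12/(M\eta)$ it reaches $w<M$ while $t\le t_0+\eta$.
\item[(2)] If $w_0\le-M^2$, then with probability at least $1-7/M$ it reaches
$r\ge K$ while $t\le t_0+1/M$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that $|w|\ge M$, $|t|\le L+1$ and $r<K$. By \eqref{eq:gamma} we have
$2\gamma-1\ge\theta hw^2/5$. The expected increment of $-1/w$ in one step is
\[
-\frac{(2\gamma-1)h}{w^2-h^2}-\frac{h^2}{w(w^2-h^2)}
\le-\frac{\theta h^2}5+\frac{2h^2}{M^3}\le-\frac{\theta h^2}6.
\]
Hence $-1/w+t/6$ is a supermartingale in this region.

For (1), stop when $w<M$ or $t>t_0+\eta$. At that moment
$\EE[t-t_0]\le6\,\EE[1/w]\le12/M$, and Markov's inequality applies.

For (2), stop when $r\ge K$, $w>-M$ or $t>t_0+1/M$. At that moment
$\EE[-1/w+(t-t_0)/6]\le1/M^2$, and both summands are nonnegative. So the second
and third alternatives have probabilities at most $1/M$ and $6/M$.
\end{proof}

The last lemma is an upper tail bound.

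\begin{lem}\label{lem:tail}
Let $r\le\si$ and $1\le d<\si$, and put $S_0=\si^2-d^2$. If
$u=d(1-\theta j/S_0)\ge2$, then
\[
T(j;r)\le(1+\theta^{-1})(u+1)e^{-u}.
\]
\end{lem}

\begin{proof}
Since $T(0;r')=0$ for $r'<K$, it suffices to bound the probability that the
second coordinate reaches $R'=\lceil\si+d\rceil$. For $0\le l\le j$ put
$\alpha_l=\theta l/S_0<1$ and $u_l=d(1-\alpha_l)\ge u$. Let
$g(l,r')=\alpha_l^{R'-r'}$, with $g(l,R')=1$.

Consider a state $(l,r')$ with $l\ge1$ and $r'<R'$. Put $s=\si-r'$, so that the
service rate is $S=\si^2-s^2$. Since $\alpha_{l-1}\le\alpha_l$, the expected
increment of $g$ is at most
\[
\gamma\,\alpha_l^{R'-r'-1}+(1-\gamma)\,\alpha_l^{R'-r'+1}-\alpha_l^{R'-r'}
=\gamma\,\alpha_l^{R'-r'-1}(1-\alpha_l)(1-S/S_0).
\]
This is nonpositive if $s\le d$, because $s>-d$. If $s>d$, then
$R'-r'-1\ge s$ and $1-S/S_0\le s^2/\si^2$. The increment is then at most
\[
\gamma\,(1-\alpha_l)\,\frac{s^2}{\si^2}\,e^{-(1-\alpha_l)s}
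\le\gamma\,\frac d{\si^2}\,u_le^{-u_l},
\]
where we used $u_l\ge2$.

For each $l$ there is at most one arrival. So the sum of $\gamma$ over the
visited states with first coordinate $l$ has expectation at most~$1$. The
probability in question is therefore at most
\[
g(j,r)+\frac d{\si^2}\sum_{l=1}^ju_le^{-u_l}
\le e^{-u}+ue^{-u}+\frac1\theta\int_u^\infty ve^{-v}\,dv,
\]
since consecutive $u_l$ differ by $d\theta/S_0\ge d\theta/\si^2$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:one}}
We use induction on~$i$. Regard $1-T$ as a piecewise constant function $F^h$ of
$(t,w)$. By Lemma~\ref{lem:mono}, it is weakly increasing in both variables. Let
$F$ be a weak-$*$ limit of $F^h$ in $L^\infty$ along a subsequence.

By \eqref{eq:single} and \eqref{eq:rates}, at lattice points we have
\begin{multline*}
(1-\theta ht)\bigl(F^h(t+\theta h^2,w-h)-F^h(t,w)\bigr)\\
+(1-\theta hw^2)\bigl(F^h(t,w+h)-F^h(t,w)\bigr)=0.
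\end{multline*}
Multiply by $\varphi(t,w)/(\theta h^2)$, where $\varphi$ is smooth with compact
support, and sum over the lattice. By Taylor's formula, the coefficient of
$F^h(t,w)$ in this sum converges uniformly to
\[
-\partial_t\varphi+\theta^{-1}\partial_w^2\varphi
-\partial_w\bigl((t-w^2)\varphi\bigr).
\]
Thus $F$ solves \eqref{eq:PDE} in the sense of distributions. The equation is
parabolic with smooth coefficients, so $F$ is smooth. By monotonicity,
$F^h\to F$ locally uniformly along the subsequence.

We check the boundary conditions. In Lemma~\ref{lem:tail} take $d=1/h$. Then
$u\to\theta(t-1)$, so $F(t,w)\to1$ as $t\to\infty$, uniformly for $w\ge0$. Next
we claim that, for $|t|<L$, large $M$ and $w<-M^2$,
\begin{equation}\label{eq:bc}
F_{i-1}(t,\infty)\le F(t,w)\le F_{i-1}(t+1/M,\infty)+7/M.
\end{equation}
For $i=1$ this follows from Lemma~\ref{lem:fast}(2), since $T=1$ for $r\ge K$.
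For $i\ge2$, apply Lemma~\ref{lem:restart} with $J=\lfloor\si^{7/6}\rfloor$. Both
its error term and $Jh^2$ tend to~$0$. By the induction hypothesis with $r=0$,
both $T^-(j)$ and $T(j;R)$ tend to $1-F_{i-1}(t,\infty)$. Now the first
inequality in \eqref{eq:bc} follows from $T\le T^-$. The second follows from
Lemmas~\ref{lem:fast}(2) and~\ref{lem:mono}, because $T$ is a martingale.

By \eqref{eq:bc} and monotonicity in $t$, the function $F$ satisfies the boundary
condition at $w=-\infty$. Theorem~\ref{thm:BV}(2) gives $F=F_i$ for every
subsequence. This proves the proposition for finite~$w$.

Finally, let $(t',w')\to(t,\infty)$. By Lemmas~\ref{lem:mono}
and~\ref{lem:fast}(1), all limit points of $F^h(t',w')$ lie between $F_i(t,M)$
and $F_i(t+\eta,M)+12/(M\eta)$. Letting first $M\to\infty$ and then $\eta\to0$
completes the proof. \qed

\section{Joint limits and moments: proof of Theorem~\ref{thm:edge}}
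\label{sec:joint}

\subsection{Joint convergence}
Consider $p$ cells, lying in fixed rows $i_1,\dots,i_p$. We use the coordinates
\eqref{eq:coord} with a common $\si$ for all of them.

\begin{prop}\label{prop:joint}
Suppose that $\si\to\infty$ and that the coordinates of $(j,r_a,K_a)$ converge to
$(t,w_a,x_a)\in\RR\times(-\infty,\infty]\times\RR$, where the $x_a$ are distinct.
Then $T(j;\vr)$ converges to
\[
\mathcal T=\PP\bigl(N(t,w_a,x_a)\ge i_a\text{ for all }a\bigr).
\]
\end{prop}

\begin{proof}
Both $T$ and $\mathcal T$ are probabilities of intersections of $p$ events. If
one event is replaced by a larger or a smaller one, then the probability of the
intersection changes by at most the change in the probability of that event. We
use this for two replacements:
\begin{enumerate}
\item[(a)] changing $r_a$, respectively $w_a$;
\item[(b)] moving the cell $\square_a$ up by one row and setting $r_a=0$,
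respectively replacing $(i_a,w_a)$ by $(i_a-1,\infty)$. If $i_a=1$, the index $a$
is deleted instead.
\end{enumerate}
The events are nested by the definition of the strip process and
by~\eqref{eq:Sturm}. The resulting errors are controlled by
Proposition~\ref{prop:one} and Theorem~\ref{thm:BV}(1).

We use induction on $\sum_ai_a$, the case $p=0$ being trivial. By (a), we may
assume that all $w_a$ are finite, and that $r_a=r_b$ whenever the limits $w_a$
and $w_b$ agree. Call $(a,b)$ an {\it inversion} if $x_a<x_b$ and $w_a>w_b$. For
fixed $\sum_ai_a$, we use a second induction on the number of inversions.

Run the coupled queues of Remark~\ref{rem:rect}, with all rates multiplied
by~$h$. We first examine admissibility. Let $x_a<x_b$, so that $K_a<K_b$ for
large~$\si$. If $(a,b)$ is not an inversion, then initially $r_a\ge r_b$, and
hence $H_a<H_b$. This persists, since for $r_a=r_b$ the rectangle of $a$ is
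contained in that of~$b$. If $(a,b)$ is an inversion, then the pair satisfies the
admissibility condition as long as $w_a-w_b\ge h(K_b-K_a)$, and this threshold
tends to~$0$.

Fix large numbers $L$ and $M$. We stop the chain as soon as $t\ge L$, or
$|w_a|\ge M$ for some $a$, or $w_a-w_b\le h(K_b-K_a)$ for one of the initial
inversions. All earlier states are admissible. By Theorem~\ref{thm:main},
$T(j;\vr)$ is the expected value of $T$ at the stopped state.

The jumps of the coordinates tend to~$0$. Uniformly on bounded sets, the drift of
$t$ tends to $1$, the drift of $w_a$ is
\[
h^2(r_aH_a-\theta j)=x_a\frac{r_a}{\si}+t-w_a^2=x_a+t-w_a^2+o(1),
\]
and the infinitesimal covariance of $w_a$ and $w_b$ is
\[
h^3\bigl(\theta j+\min(r_a,r_b)\min(H_a,H_b)\bigr)=2/\theta+o(1).
\]
By the diffusion approximation theorem \cite[Section~11.2]{SV}, the coordinates
converge in distribution, up to their exit from any bounded box, to the solutions
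$W_a$ of \eqref{eq:SDE} with parameters $x_a$ and one common Brownian motion.

Our stopping rule is almost surely continuous at the limit path. Indeed, each
$W_a$ crosses the levels $\pm M$ as soon as it reaches them. Also, $W_a-W_b$ is
differentiable, with derivative $x_a-x_b\ne0$ at each of its zeros. So the
stopped states converge in distribution, and by Skorokhod's representation we may
assume that they converge almost surely. By the Markov property, $\mathcal T$ is
the expected value of $\mathcal T$ at the stopped state of the diffusion. It
remains to bound $\limsup|T-\mathcal T|$ at the stopped state. There are four
cases.
\begin{description}
\item[\sc Case 1] $W_a=W_b$ for an initial inversion $(a,b)$. No new inversions
have appeared, so the second induction gives $T-\mathcal T\to0$.
\item[\sc Case 2] $W_a=-M$ for some $a$. We apply (b) and the first induction.
The error is at most twice the supremum of
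$F_{i_a}(x_a+t',-M)-F_{i_a-1}(x_a+t',\infty)$ over $t\le t'\le L$. By
Theorem~\ref{thm:BV}(2), this tends to $0$ as $M\to\infty$.
\item[\sc Case 3] $W_a=M$ for some $a$. The drifts are bounded above up to
time~$L$, so the probability of this case tends to $0$ as $M\to\infty$.
\item[\sc Case 4] The time is $L$. By Proposition~\ref{prop:one}, both
$\limsup T$ and $\mathcal T$ are at most $1-F_{i_1}(x_1+L,W_1(L))$. The
contribution of this case is thus at most the probability that $W_1$ explodes
after time~$L$. This tends to $0$ as $L\to\infty$.
\end{description}
Letting first $M\to\infty$ and then $L\to\infty$ proves the proposition.
\end{proof}

Now take $\si=\sqrt{\theta n}$, $j=n$, $r_a=r$ and $i_a=a$. Then $t=0$,
$1/h=\theta^{2/3}n^{1/3}$ and $1/(\si h^2)=\theta^{5/6}n^{1/6}$. By
Proposition~\ref{prop:joint} and Theorem~\ref{thm:BV}(1),
\[
\PP_n\bigl(\nu^r_a\ge2\sqrt{\theta n}+x_a\theta^{5/6}n^{1/6}
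\text{ for all }a\bigr)\longrightarrow\PP(\xi_a^w\ge x_a\text{ for all }a)
\]
whenever the $x_a$ are distinct. Such vectors are dense in $\RR^p$, which proves
the convergence in distribution in Theorem~\ref{thm:edge}.

\subsection{Moments}
Let $\si_0=\sqrt{\theta n}$ and $X_n=(\ka_1-2\si_0)/(\theta^{5/6}n^{1/6})$. The
last assertion of Theorem~\ref{thm:edge} follows by uniform integrability from
the next lemma.

\begin{lem}
There are constants $C,c>0$, depending only on $\theta$, such that
$\PP_n(|X_n|\ge x)\le Ce^{-cx}$ for all $n\ge1$ and $x\ge0$.
\end{lem}

\begin{proof}
We may assume that $n$ and $x$ are large. For an integer $K$, we start the queue
at $(n,0)$ and use the coordinates with $\si=K/2$. Let $t_0$ be the initial value
of~$t$.

First let $K=2\si_0+x\theta^{5/6}n^{1/6}$. Then
$t_0\ge\frac x2(\si_0/\si)^{1/3}\ge cx^{2/3}$. In Lemma~\ref{lem:tail} we take
$d=\sqrt{t_0/2}/h\le\si/\sqrt2$. Then $u\ge\theta(t_0/2)^{3/2}\ge cx$, which
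gives the bound for the upper tail.

Now let $K=2\si_0-x\theta^{5/6}n^{1/6}$, and suppose that $\si^2\ge\si_0^2/2$.
Write $t_0=-2a^2$ with $a>0$. Then $a^2\ge x/4$ and $\theta h|t_0|\le1$. As long
as $t\le-a^2$ and $r<K$, Equation \eqref{eq:gamma} gives
$2\gamma-1\ge\theta h(w^2+a^2)/3$. By Taylor's formula, the expected increment of
$\arctan(w/a)$ is then at most
\[
-\frac{\theta h^2a}3+\frac{h^2}{2a^2}\le-\frac{\theta h^2a}4.
\]
So, from any state, the expected number of steps spent in this region is at most
$4\pi/(\theta h^2a)$. Consequently, in each block of
$\lceil8\pi/(\theta h^2a)\rceil$ steps, the queue leaves the region with
conditional probability at least~$\frac12$. If it avoids ruin, it spends at least
$a^2/(\theta h^2)$ steps there. By Theorem~\ref{thm:Jack},
\[
\PP_n(\ka_1<K)\le Ce^{-ca^3}\le Ce^{-c'x^{3/2}}.
\]
This covers all $x$ up to a constant multiple of $n^{1/3}$. Since
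$X_n\ge-Cn^{1/3}$, the bound extends to all $x$ after a change of constants.
\end{proof}

\section{Final questions}\label{sec:questions}

Our proof of Theorem~\ref{thm:Jack} shows that two functions satisfy the same
recurrence. It does not construct the queue from a permutation.

\begin{quest}
Is there a direct coupling of a random permutation with the $(1,K)$-queue, or of
a random involution with the $(2,K)$-queue, under which ruin corresponds to an
increasing subsequence of length~$K$?
\end{quest}

Theorem~\ref{thm:SYT} concerns only the coefficient of $x_1x_2\cdots x_n$ in the
bounded Littlewood sums of~\cite{HKKO}.

\begin{quest}
Which other specializations of these sums, and of their Macdonald analogues, are
ruin probabilities of one-dimensional chains?
\end{quest}

Li~\cite{Li} recently proved that the length of the longest increasing
subsequence of a random permutation has a log-concave distribution. B\'ona,
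Lackner and Sagan~\cite{BLS} conjectured the same for involutions.

\begin{quest}
Can Theorem~\ref{thm:SYT} be used to show that $t_k(n)-t_{k-1}(n)$ is
log-concave in~$k$ for every~$n$?
\end{quest}

\begin{thebibliography}{99}

\bibitem{Ao} K. Aomoto, Jacobi polynomials associated with Selberg integrals,
{\it SIAM J. Math. Anal.} {\bf18} (1987), 545--549.

\bibitem{BDJ} J. Baik, P. Deift and K. Johansson, On the distribution of the
length of the longest increasing subsequence of random permutations,
{\it J. Amer. Math. Soc.} {\bf12} (1999), 1119--1178.

\bibitem{BR3} J. Baik and E. M. Rains, Limiting distributions for a polynuclear
growth model with external sources, {\it J. Stat. Phys.} {\bf100} (2000),
523--541.

\bibitem{BR1} J. Baik and E. M. Rains, Algebraic aspects of increasing
subsequences, {\it Duke Math. J.} {\bf109} (2001), 1--65.

\bibitem{BR2} J. Baik and E. M. Rains, The asymptotics of monotone subsequences
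of involutions, {\it Duke Math. J.} {\bf109} (2001), 205--281.

\bibitem{BFK} F. Bergeron, L. Favreau and D. Krob, Conjectures on the
enumeration of tableaux of bounded height, {\it Discrete Math.} {\bf139} (1995),
463--468.

\bibitem{BG} F. Bergeron and F. Gascon, Counting Young tableaux of bounded
height, {\it J. Integer Seq.} {\bf3} (2000), Article 00.1.7.

\bibitem{BV} A. Bloemendal and B. Vir\'ag, Limits of spiked random matrices~I,
{\it Probab. Theory Related Fields} {\bf156} (2013), 795--825.

\bibitem{BLS} M. B\'ona, M.-L. Lackner and B. E. Sagan, Longest increasing
subsequences and log concavity, {\it Ann. Comb.} {\bf21} (2017), 535--549.

\bibitem{BOO} A. Borodin, A. Okounkov and G. Olshanski, Asymptotics of
Plancherel measures for symmetric groups, {\it J. Amer. Math. Soc.} {\bf13}
(2000), 481--515.

\bibitem{BP} A. Borodin and L. Petrov, Nearest neighbor Markov dynamics on
Macdonald processes, {\it Adv. Math.} {\bf300} (2016), 71--155.

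\bibitem{DF} M. Do\l\c{e}ga and V. F\'eray, Gaussian fluctuations of Young
diagrams and structure constants of Jack characters, {\it Duke Math. J.}
{\bf165} (2016), 1193--1282.

\bibitem{DE} I. Dumitriu and A. Edelman, Matrix models for beta ensembles,
{\it J. Math. Phys.} {\bf43} (2002), 5830--5847.

\bibitem{FR} P. J. Forrester and E. M. Rains, A Fuchsian matrix differential
equation for Selberg correlation integrals, {\it Comm. Math. Phys.} {\bf309}
(2012), 771--792.

\bibitem{Ge} I. M. Gessel, Symmetric functions and P-recursiveness,
{\it J. Combin. Theory Ser.~A} {\bf53} (1990), 257--285.

\bibitem{GH} A. Guionnet and J. Huang, Rigidity and edge universality of
discrete $\beta$-ensembles, {\it Comm. Pure Appl. Math.} {\bf72} (2019),
1875--1982.

\bibitem{HKKO} J. Huh, J. S. Kim, C. Krattenthaler and S. Okada, Bounded
Littlewood identities with fixed number of odd rows or odd columns, arXiv
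preprint, October 2025.

\bibitem{Jo} K. Johansson, Discrete orthogonal polynomial ensembles and the
Plancherel measure, {\it Ann. of Math.} {\bf153} (2001), 259--296.

\bibitem{Ke} S. V. Kerov, Anisotropic Young diagrams and Jack symmetric
functions, {\it Funct. Anal. Appl.} {\bf34} (2000), 41--51.

\bibitem{Li} Y. Li, Log-concavity of longest increasing subsequence,
arXiv:2610.36483.

\bibitem{Mac} I. G. Macdonald, {\it Symmetric Functions and Hall Polynomials},
second edition, Oxford University Press, 1995.

\bibitem{Ok} A. Okounkov, Random matrices and random permutations,
{\it Int. Math. Res. Not.} (2000), 1043--1095.

\bibitem{RRV} J. A. Ram\'\i rez, B. Rider and B. Vir\'ag, Beta ensembles,
stochastic Airy spectrum, and a diffusion, {\it J. Amer. Math. Soc.} {\bf24}
(2011), 919--944.

\bibitem{SV} D. W. Stroock and S. R. S. Varadhan, {\it Multidimensional
Diffusion Processes}, Springer, 1979.

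\end{thebibliography}

\end{document}
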